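\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lim}{\operatorname{Lim}}
\newtheorem{thm}{Theorem}
\newtheorem{Prop}[thm]{Proposition}
\newtheorem{Lem}[thm]{Lemma}
\newtheorem{Cor}[thm]{Corollary}

\title{Metric growth in Liouville quantum gravity is a\\ quantum Loewner evolution for $\gamma\in(0,2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Loewner chain generated by a growing ball of the $\gamma$-Liouville quantum gravity metric. For every $\gamma\in(0,2)$, we show that its driving measure is the renormalized exponential $e^{-\xi\varphi}$ of the harmonic field $\varphi$ seen from the unexplored region, where $\xi=\gamma/d_\gamma$. Metric growth is therefore a quantum Loewner evolution with parameter $\eta=0$, as predicted by Miller and Sheffield. We identify the renormalization up to a bounded factor, which gives an exact counterpart of Watabiki's equation for $d_\gamma$.
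\end{abstract}

\tableofcontents

\section{Introduction and main statement}

Liouville quantum gravity (LQG) is the random geometry obtained by exponentiating a Gaussian free field (GFF) $h$. Its metric $D_h$ is the limit of the Liouville first passage percolation metrics $e^{\xi h_\delta}ds$. Tightness was proved in \cite{DDDF20} and uniqueness in \cite{GM21}, building on \cite{DFGPS20,GM20}. Throughout,
\[
\gamma\in(0,2),\qquad \xi=\gamma/d_\gamma,\qquad Q=2/\gamma+\gamma/2,
\]
where $d_\gamma>2$ is the dimension of LQG \cite{DG20}.

Before this construction, Miller and Sheffield \cite{MS16} had proposed a dynamical description of LQG balls, the \emph{quantum Loewner evolution} QLE$(\gamma^2,0)$. A QLE is a cycle of three relations. A measure on the circle drives a Loewner chain. The chain transports a harmonic function, which also receives Gaussian noise. The measure is in turn a renormalized exponential of this harmonic function. For $\gamma=\sqrt{8/3}$, such a process was constructed from SLE$_6$ and used to define a metric \cite{MS16,MS20}. For general $\gamma$, the first two relations hold for the balls of $D_h$ by the Markov property of the field. The third is the one that closes the equation. It is the starting point of the formal invariance equation of Dub\'edat and Falconet \cite{DF23}, and it has remained conjectural. We prove it for all $\gamma\in(0,2)$.

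Let $h$ be a whole-plane GFF with zero average on the unit circle, and let $D=D_h$. Fix $v$ with $|v|>1$ and set $d(x)=D(v,x)$. For $t<d(0)$, let $O_t$ be the connected component of $\{d>t\}$ containing the \emph{target} $0$. We follow $O_t$ from the first time at which it is contained in the unit disk $\D$, and we parametrize it by capacity. That is, $\Omega_s=O_{t(s)}$ for $s\ge0$, where $t(s)$ is chosen so that the conformal radius of $\Omega_s$ seen from $0$ is $e^{-s}$ times that of $\Omega_0$.

Let $g_s:\Omega_s\to\D$ be the conformal map with $g_s(0)=0$ and $g_s'(0)>0$, and let $f_s=g_s^{-1}$. There are probability measures $\nu_s$ on $\partial\D$ such that
\begin{equation}\label{eq:Loewner}
\partial_s g_s(x)=g_s(x)\int\frac{\zeta+g_s(x)}{\zeta-g_s(x)}\,\nu_s(d\zeta).
\end{equation}
Let $u_s$ be the harmonic extension to $\Omega_s$ of the values of $h$ outside $\Omega_s$. The \emph{boundary field} is the harmonic function on $\D$ given by
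\[
\varphi_s=u_s\circ f_s+Q\log|f_s'|.
\]
For $\delta\in(0,1)$, we regularize its exponential by the measure
\begin{equation}\label{eq:defA}
A_\delta(ds,dw)=\delta\,(1-|w|^2)^{\delta-\xi Q}\,e^{-\xi\varphi_s(w)}\,d^2w\,dt(s).
\end{equation}
This is an average, over the radii $1-y$, of the measures $y^{1-\xi Q}e^{-\xi\varphi_s((1-y)e^{i\theta})}d\theta\,dt$. The typical value of $\log(1/y)$ in this average is of order $1/\delta$. Our main result is the following.

\begin{thm}\label{thm:main}
Let $\gamma\in(0,2)$. There are deterministic constants $c_\delta$, bounded away from $0$ and $\infty$ as $\delta\to0$, such that for every continuous function $\psi$ with compact support in $[0,\infty)\times\overline\D$,
\[
c_\delta^{-1}\int\psi\,dA_\delta\ \longrightarrow\ \int_0^\infty\!\!\int_{\partial\D}\psi(s,\zeta)\,\nu_s(d\zeta)\,ds\qquad\text{in }L^1\text{ as }\delta\to0.
\]
\end{thm}

In words, when time is measured by the radius $t$ of the ball, the driving measure is $e^{-\xi\varphi}\,d\theta\,dt$. It is recovered from the boundary field alone, by an explicit local formula. The scaling relation of \cite{MS16} reads $\alpha Q=\beta-\eta-1$, where $e^{\alpha\varphi}$ is renormalized by $y^\beta$. The theorem gives $\alpha=-\xi$ and $\beta=1-\xi Q$, hence $\eta=0$.

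\begin{Cor}\label{cor:Watabiki}
For $S>0$, almost surely,
\[
\int_0^S\!\int_\D(1-|w|^2)^{-a}e^{-\xi\varphi_s(w)}\,d^2w\,dt(s)<\infty\quad\Longleftrightarrow\quad a<\xi Q.
\]
\end{Cor}

For the harmonic part of a free-boundary GFF, the corresponding threshold is $1-\xi^2$. The equation $\xi Q=1-\xi^2$ is Watabiki's prediction for $d_\gamma$ \cite{Wa93}, which is false for small $\gamma$ \cite{DGo19}. Corollary \ref{cor:Watabiki} says that the equation becomes exact, for all $\gamma$, once the free field is replaced by the true boundary field.

These results have limits. They do not compute $d_\gamma$, since the law of $\varphi_s$ is not explicit. We do not prove that $c_\delta$ converges, that the average over radii can be removed, or that solutions of the QLE equations are unique.

\subsection{Strategy of the proof and comparison with previous works}

The constructions in \cite{MS16} apply to parameters for which the boundary field is an explicit Gaussian field, and the driving measure is then a Gaussian multiplicative chaos. No such description is available here. Moreover, the points that carry $\nu$ are exceptional, since they lie on the boundary of the ball and have large harmonic measure. Our argument never identifies the local law of the field at these points.

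\paragraph{Two clocks.} Both sides of Theorem \ref{thm:main} can be written as integrals over deterministic points $x$, with the same weight. On one side we integrate the logarithm of the conformal radius at $x$. On the other we integrate the radius of the ball, in units of the LQG length scale at $x$. The weight is adapted, so the Markov property remains available at every scale. This is a form of Halsey's electrostatic relation for Laplacian growth \cite{Ha87}.

\paragraph{Moment estimates.} We show that the second clock is never much faster than the first, whatever the boundary data. The proof builds a flat metric from the harmonic function and follows a radius of its largest unramified disk, as in the classical proof of Bloch's theorem.

\paragraph{Renewal.} At a positive fraction of the scales, we insert a shortcut by a Cameron--Martin shift. By confluence of geodesics, the growth behind the shortcut forgets the past. By a boundary Harnack estimate, so does the harmonic measure, up to a scalar factor.

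\paragraph{Contraction.} The renewal strictly improves the best constant in a comparison of the two clocks, unless this constant is already small. This is a Doeblin-type argument. The use of shortcuts to improve an optimal constant is borrowed from \cite{GM21}. A martingale estimate then turns the comparison of conditional expectations into convergence.

\section{Description of the growth and of the approximations}

We write $B(x,r)$ for Euclidean disks and $B_r=B(0,r)$. Constants $C,c>0$ depend only on $\gamma$ unless we say otherwise.

\subsection{Basic properties of the metric and of the field}

We use the following results.
\begin{enumerate}
\item[(M1)] \cite{DFGPS20,GM21} The metric $D_h$ is proper and geodesic, and it induces the Euclidean topology. Its internal metric on an open set $U$ is determined by $h|_U$. For continuous $F$, one has $D_{h+F}=e^{\xi F}\cdot D_h$. For $a\neq0$, one has $D_h(a\cdot+b,a\cdot+b)=D_{h(a\cdot+b)+Q\log|a|}$.
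\item[(M2)] \cite[Proposition 3.9]{DFGPS20} The diameter of $\overline B_1$ for the internal metric on $B_2$ has finite moments of all orders less than $4d_\gamma/\gamma^2$. In particular, it has a finite second moment.
\item[(M3)] (Strong confluence, \cite{BK25}.) Almost surely, if geodesics $\Gamma_n$ converge in the Hausdorff sense to a nonconstant geodesic $\Gamma$, then $\Gamma_n$ meets $\Gamma$ for all large $n$.
\end{enumerate}

At arbitrarily small scales around $0$, there is a loop that is shorter than the distance across a smaller annulus. Hence $O_t$ shrinks to $\{0\}$ as $t\uparrow d(0)$. The domains $\Omega_s$ are simply connected, because $\{d\le t\}$ is connected and contains $v$. The function $d$ has no local minimum except $v$. It follows that $t\mapsto O_t$ is continuous in the Carath\'eodory sense, and that $s\mapsto t(s)$ is continuous and strictly increasing. Then \eqref{eq:Loewner} is the Loewner--Kufarev theorem. We use Koebe's theorems, Beurling's estimate and extremal length freely, see \cite{Po92}.

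Let $(\F_s)$ be the usual filtration generated by the growth and by the field outside $\Omega_s$. Metric balls are local sets \cite{SS13,GM20}. Thus, for a stopping time $\sigma$, conditionally on $\F_\sigma$, the field $h|_{\Omega_\sigma}$ is $u_\sigma$ plus a zero-boundary GFF. Let $R_s(x)$ be the conformal radius of $\Omega_s$ seen from $x$, and let $\tau_s(x)=-\log R_s(x)$. Until $x$ leaves $\Omega_s$, the process $u_s(x)$ is a continuous local martingale with quadratic variation $\tau_s(x)-\tau_0(x)$, see \cite[Proposition 6.5]{MS16a}.

We also recall a standard Gaussian estimate. Consider a zero-boundary GFF in a simply connected domain $\Omega\supset B(x,r)$, and its harmonic extension $\mathfrak h$ from $\partial B(x,r)$. The variance of $\mathfrak h(x)$ is $\log(R_\Omega(x)/r)$, where $R_\Omega$ is the conformal radius. For fixed $\alpha<1$, the oscillation of $\mathfrak h$ on $B(x,\alpha r)$ has Gaussian tails, uniformly in $\Omega$, $x$ and $r$. This remains true after weighting by $e^{2\xi\mathfrak h(x)}$.

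\subsection{The two clocks}

For $x\in\Omega_s$, set
\[
Y_s=1-|g_s|^2,\qquad \ell_s=R_s^{\xi Q}e^{\xi u_s},\qquad m_s=|g_s'|^2Y_s^\delta=Y_s^{2+\delta}e^{2\tau_s}.
\]
We put $m_s=0$ outside $\Omega_s$. Differentiating \eqref{eq:Loewner} gives
\begin{equation}\label{eq:Hadamard}
\partial_s\log Y_s=-\int\frac{2|g_s|^2}{|\zeta-g_s|^2}\,\nu_s(d\zeta),\qquad
\partial_s\tau_s=\int\frac{Y_s^2}{|\zeta-g_s|^4}\,\nu_s(d\zeta).
\end{equation}

A \emph{test function} is a random continuous function $\psi(s,x,w)\ge0$ on $[0,\infty)\times\overline\D\times\overline\D$ that is bounded by a deterministic constant and vanishes for $s$ outside a deterministic interval $[s_0,S]$, with $s_0>0$. It is \emph{adapted} if $\psi(s,\cdot,\cdot)$ is $\F_s$-measurable. We write $\psi_s(x)=\psi(s,x,g_s(x))$ and
\[
A_\delta(\psi)=\delta\int d^2x\int\psi_s(x)\,m_s(x)\,\frac{dt(s)}{\ell_s(x)},\qquad
N_\delta(\psi)=\delta\int d^2x\int\psi_s(x)\,m_s(x)\,d\tau_s(x).
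\]
The change of variables $w=g_s(x)$ shows that $A_\delta$ agrees with \eqref{eq:defA}. We write $A_\delta[s,s']$ and $N_\delta[s,s']$ for the mass of a time interval. For $|\zeta|=1$,
\[
\delta\int_\D(1-|w|^2)^\delta\frac{(1-|w|^2)^2}{|\zeta-w|^4}\,d^2w=\pi\Big(2-\frac{\delta}{1+\delta}\Big),
\]
and this mass concentrates at $\zeta$ as $\delta\to0$. Therefore $N_\delta[s,s']\le2\pi(s'-s)$ and, if $\psi$ does not depend on $x$,
\begin{equation}\label{eq:Nlimit}
N_\delta(\psi)\longrightarrow2\pi\int\!\!\int\psi(s,\zeta)\,\nu_s(d\zeta)\,ds.
\end{equation}
The theorem thus amounts to the asymptotic proportionality of $A_\delta$ and $N_\delta$.

We fix a sequence $\delta\to0$ and a nonprincipal ultrafilter on it, and denote the corresponding limit by $\Lim$. We set
\[
\|\psi\|=\Lim\E N_\delta(\psi).
\]
This is additive in $\psi$. It suffices to prove the theorem along every such ultrafilter.

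\subsection{Windows}

For an integer $k\ge\tau_0(x)$, let $\sigma_k(x)$ be the time at which $\tau_s(x)=k$. We set $\sigma_k(x)=\infty$ if $x$ leaves $\Omega_s$ before that time, or if $k<\tau_0(x)$. The $k$-th \emph{window} of $x$ starts at $\sigma_k(x)$ and lasts until $\tau_s(x)=k+1$ or $x$ leaves $\Omega_s$. A superscript $(k)$ denotes evaluation at time $\sigma_k(x)$, with $m^{(k)}=0$ if $\sigma_k(x)=\infty$. Define
\[
M_\delta(\psi)=\delta\int\sum_k m^{(k)}\psi^{(k)}\,d^2x .
\]
Since $Y_s$ is nonincreasing,
\begin{equation}\label{eq:mono}
m_{s'}\le e^{2L}(Y_{s'}/Y_s)^2m_s\qquad\text{if }s\le s'\text{ and }\tau_{s'}-\tau_s\le L.
\end{equation}
Thus $m^{(k)}$ is at most $e^2\int m\,d\tau$, the integral being over the previous window. For the first window of $x$, it is at most $e^2|g_0'|^2$. As $\int|g_0'|^2=\pi$, we get $M_\delta[0,S]\le C(S+\delta)$. A bounded number of initial windows of each $x$ contributes $O(\delta)$, and so do the windows with $k\le k_0$, for fixed $k_0$.

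\begin{Lem}[Freezing]\label{lem:freeze}
Let $\psi$ be a test function and let $\eta>0$. There are bounded random variables $\omega_k\downarrow0$ such that, if $s\le s'$, $x\in\Omega_{s'}$, $\tau_s(x)\ge k$ and $\tau_{s'}(x)-\tau_s(x)\le L$, then
\begin{equation}\label{eq:freeze}
m_{s'}|\psi_{s'}-\psi_s|\le\omega_k\,m_{s'}+\eta^2e^{2L}(\sup\psi)\,m_s\qquad\text{at }x.
\end{equation}
In particular, $e^{-2}\|\psi\|\le\Lim\E M_\delta(\psi)\le e^2\|\psi\|$.
\end{Lem}

\begin{proof}
We may assume that $s\le S$. If $Y_{s'}<\eta Y_s$, we use \eqref{eq:mono}. Otherwise, \eqref{eq:Loewner}, \eqref{eq:Hadamard} and Cauchy--Schwarz give
\begin{equation}\label{eq:move}
|g_{s'}(x)-g_s(x)|^2\le2(s'-s)\log(1/\eta).
\end{equation}
Moreover, $t(s')-t(s)\le D(x,\partial\Omega_s)$, and $x$ is within Euclidean distance $e^{-k}$ of $\partial\Omega_s$. So $s'-s\to0$ uniformly as $k\to\infty$, and \eqref{eq:freeze} follows from the continuity of $\psi$.

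For the last assertion, compare $m^{(k)}$ with the integral of $m\,d\tau$ over the two adjacent windows, using \eqref{eq:mono}. Replace the values of $\psi$ using \eqref{eq:freeze}. Then let $\delta\to0$, $k\to\infty$ and $\eta\to0$, in this order.
\end{proof}

\section{Moment estimates}

\subsection{Distance to the boundary}

The point of the next estimate is that it is uniform over the harmonic function.

\begin{Lem}\label{lem:exit}
For every stopping time $\sigma$ and every $x$, on the event $\{x\in\Omega_\sigma\}$,
\[
\E\big(D(x,\partial\Omega_\sigma)^2\mid\F_\sigma\big)\le C\,\ell_\sigma(x)^2.
\]
\end{Lem}

\begin{proof}
We condition on $\F_\sigma$ and drop $\sigma$ from the notation. Set $q=\xi(Q-\xi)$, which is positive since $\xi<1<Q$.

\textit{Step 1:} Cost of a disk. Let $B(x',4r)\subset\Omega$. On this disk, the field is the sum of $u$, of a zero-boundary GFF and of an independent harmonic function $\mathfrak h$. The bound (M2) also holds for a zero-boundary GFF on $B_4$, as one sees by conditioning the harmonic part of the whole-plane field to be bounded. By scaling and the Gaussian estimate for $\mathfrak h$, the $L^2$ norm of the $D$-diameter of $B(x',r)$ is at most
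\[
Cr^{\xi Q}\big(R(x')/r\big)^{\xi^2}\sup_{B(x',2r)}e^{\xi u}.
\]
Let $G:\Omega\to\D$ be conformal with $G(x)=0$. Then $R\le1/|G'|$, with equality at $x$. In terms of the harmonic function $H=\xi u-\xi^2\log|G'|$, the previous bound is at most
\begin{equation}\label{eq:cost}
Cr^{q}\sup_{B(x',2r)}e^{H}.
\end{equation}

\textit{Step 2:} A flat metric. Let $\Phi$ be holomorphic on $\Omega$, with $\Phi(x)=0$ and $|\Phi'|=e^{H/q}$. Let $B_{r_*}$ be the largest disk on which the local inverse $\Theta$ of $\Phi$ extends with values in $\Omega$. The map $\Theta$ is univalent, and by the Schwarz lemma,
\[
r_*\le R(x)|\Phi'(x)|=\ell(x)^{1/q}.
\]
By maximality, $\Theta$ does not extend past some point $b\in\partial B_{r_*}$. Since $\Phi'$ never vanishes, $\Theta(\lambda b)$ leaves every compact subset of $\Omega$ as $\lambda\uparrow1$.

\textit{Step 3:} Chaining. Take $\alpha<1$ close to $1$, and set
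\[
b_j=(1-\alpha^j)b,\qquad x_j=\Theta(b_j),\qquad r_j=\alpha^jr_*|\Theta'(b_j)|/32.
\]
We apply Koebe's theorems to $\Theta$ on $B(b_j,\alpha^jr_*)$. They give $B(x_j,4r_j)\subset\Omega$ and $x_{j+1}\in B(x_j,r_j)$. They also give $|\Phi'|\le C/|\Theta'(b_j)|$ on $B(x_j,2r_j)$. The cost \eqref{eq:cost} of the $j$-th disk is therefore at most $C(\alpha^jr_*)^q$. These costs sum to at most $C\ell(x)$, and the disks join $x$ to $\partial\Omega$.
\end{proof}

\subsection{Upper bounds}

\begin{Prop}\label{prop:upper}
For deterministic $s\le s'$,
\begin{equation}\label{eq:L2}
\E\big(A_\delta[s,s']^2\big)\le C(s'-s+\delta)^2.
\end{equation}
For every test function, $\Lim\E A_\delta(\psi)\le C\|\psi\|$. For fixed $r$ and $S$, the expected $A_\delta$-mass and $N_\delta$-mass of $\{s\le S,\ R_s(x)\ge r\}$ tend to $0$.
\end{Prop}

We use the following approximation, both here and in Section \ref{sec:conv}. Let $\psi$ vanish for $s\le s_0$. Let $s_i=s_0+i/n$, and let $(\theta_i)$ be the piecewise linear partition of unity with $\theta_i$ supported on $[s_{i-1},s_{i+1}]$. Then
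\[
\psi^n(s,\cdot)=\sum_{i\ge0}\theta_i(s)\,\E\big(\psi(s,\cdot)\mid\F_{s_{(i-1)\vee0}}\big)
\]
is an adapted test function, which also vanishes for $s\le s_0$. We will show that, for $Z=A$ and for $Z=N$,
\begin{equation}\label{eq:adapt}
\lim_{n\to\infty}\Lim\E\big|\E\big(Z_\delta(\psi)-Z_\delta(\psi^n)\mid\F_{s_0}\big)\big|=0.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:upper} and of \eqref{eq:adapt}]
\textit{Step 1:} One window. Let $\sigma$ be a stopping time. Follow $x$ from time $\sigma$ until $\tau_s(x)$ has increased by $1$ or $x$ has left the domain. Meanwhile, $t$ increases by at most $D(x,\partial\Omega_\sigma)$, and $u_s(x)-u_\sigma(x)$ has quadratic variation at most $1$. By Lemma \ref{lem:exit}, Cauchy--Schwarz and \eqref{eq:mono},
\begin{equation}\label{eq:window}
\E\Big(\int m_s\,\frac{dt(s)}{\ell_s}\ \Big|\ \F_\sigma\Big)\le Cm_\sigma,
\end{equation}
where the integral is over this period. This gives the last assertion for $A_\delta$. For $N_\delta$, it follows from \eqref{eq:mono}.

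\textit{Step 2:} Second moment. Let $\sigma\in[s,s']$ be a stopping time. Apply \eqref{eq:window} at $\sigma$ and at the successive times before $s'$ at which $\tau(x)-\tau_\sigma(x)$ is an integer. Bound each weight, except the first, by the integral of $m\,d\tau$ over the previous period. This yields
\[
\E(A_\delta[\sigma,s']\mid\F_\sigma)\le C\delta\int|g_\sigma'|^2+C\,\E(N_\delta[\sigma,s']\mid\F_\sigma)\le C(s'-s+\delta).
\]
The energy inequality for continuous increasing processes gives \eqref{eq:L2}.

\textit{Step 3:} Proof of \eqref{eq:adapt}. By \eqref{eq:L2} and Doob's inequality, we may approximate $\psi$ in $L^2$ for the supremum norm. It is then enough to treat $\psi=V\psi_0$, where $V$ is a bounded random variable and $\psi_0$ is deterministic. Let $V_i=\E(V\mid\F_{s_{i\vee0}})$. Since $Z_\delta(\theta_i\psi_0)$ is $\F_{s_{i+1}}$-measurable, the expectation in \eqref{eq:adapt} is at most
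\[
\sum_i\E\big|Z_\delta(\theta_i\psi_0)(V_{i+1}-V_{i-1})\big|\le C_{\psi_0}(n^{-1}+\delta)\sum_i\|V_{i+1}-V_{i-1}\|_{L^2}.
\]
There are $O(n)$ terms. By orthogonality of martingale increments, the last sum is $O(\sqrt n)$.

\textit{Step 4:} Domination. By \eqref{eq:adapt}, we may assume that $\psi$ is adapted. In the $k$-th window, replace $\psi_s$ by $\psi^{(k)}$ using \eqref{eq:freeze}. The two error terms are negligible, by \eqref{eq:L2} and \eqref{eq:window} respectively. Then \eqref{eq:window} gives $\Lim\E A_\delta(\psi)\le C\Lim\E M_\delta(\psi)$, and we conclude by Lemma \ref{lem:freeze}.
\end{proof}

\section{Tame windows}

Fix a horizon $S$, and set $\eta_0=e^{-5}/2$. We say that the $k$-th window of $x$ \emph{survives} if $\sigma_{k+5}(x)\le S$ and $Y^{(k+5)}\ge\eta_0Y^{(k)}$. Let $O^{(k)}$ be the oscillation of $u^{(k)}$ on $B(x,e^{-k}/8)$. The window is \emph{tame} if
\[
\sigma_k(x)\le S,\qquad Y^{(k)}\le e^{-k/3},\qquad O^{(k)}\le M_0,\qquad\Pro(\text{survival}\mid\F_{\sigma_k(x)})\ge\eta_0^2.
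\]
This event is $\F_{\sigma_k(x)}$-measurable. The constant $M_0$ is fixed in the next proof.

\begin{Prop}\label{prop:tame}
There are $M_0$ and $c>0$, independent of $S$, such that for every adapted test function vanishing for $s\ge S$,
\begin{equation}\label{eq:tame}
\limsup_{k\to\infty}\ e^{2k}\int\E\big(\psi^{(k)}(Y^{(k)})^2;\ \text{tame}\big)\,d^2x\ge c\|\psi\|.
\end{equation}
Moreover, $\Lim\E A_\delta[0,S]\ge cS$.
\end{Prop}

\begin{proof}
For a family $U=(U^{(k)}(x))$ of nonnegative random variables, write
\[
\langle U\rangle=\Lim\delta\,\E\int\sum_km^{(k)}\psi^{(k)}U^{(k)}\,d^2x.
\]
By Lemma \ref{lem:freeze}, $\langle1\rangle\ge e^{-2}\|\psi\|$.

\textit{Step 1:} Survival. Shift the index by $5$ in $\langle1\rangle$, and replace $\psi^{(k+5)}$ by $\psi^{(k)}$ using \eqref{eq:freeze}. On $\{\sigma_{k+5}\le S\}$, we have $m^{(k+5)}\le e^{10}m^{(k)}(\eta_0^2+1_{\text{survival}})$. Let $p^{(k)}$ be the conditional probability of survival. Since $e^{10}\eta_0^2=1/4$,
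\[
\langle1\rangle\le\tfrac14\langle1\rangle+e^{10}\langle p\rangle\le\tfrac12\langle1\rangle+e^{10}\langle1_{p\ge\eta_0^2}\rangle .
\]
Hence $\langle1_{p\ge\eta_0^2}\rangle\ge c\langle1\rangle$.

\textit{Step 2:} Oscillation. On $B(x,e^{-k}/8)$, the function $u^{(k)}$ is a conditional expectation of the harmonic extension of $h$ from $\partial B(x,e^{-k}/5)$. So $O^{(k)}$ has bounded moments. Apply the same remark to $u^{(k+j)}-u^{(k)}$, conditionally on $\F_{\sigma_k}$, and use the gradient estimate for the harmonic function $u^{(k)}$. For $l\in\{4,8\}$, we get
\[
\E\big((O^{(k+j)})^l;\ \sigma_{k+j}<\infty\mid\F_{\sigma_k}\big)\le(Ce^{-j})^l(O^{(k)})^l+C_j.
\]
We also have $m^{(k+j)}\le e^{2j}m^{(k)}$. For a fixed large $j$, it follows that
\begin{equation}\label{eq:Lyap}
\E\big(m^{(k+j)}(O^{(k+j)})^l\mid\F_{\sigma_k}\big)\le\tfrac12m^{(k)}(O^{(k)})^l+Cm^{(k)}.
\end{equation}

We may restrict the integral to points $x$ at distance at least $r_0$ from $\partial\Omega_0$. Indeed, $\psi$ vanishes for $s\le s_0$ and $\overline\Omega_{s_0}\subset\Omega_0$, so the error in $\langle1\rangle$ vanishes as $r_0\to0$. After this restriction, the first $j$ windows have bounded index, and they contribute $O(\delta)$ to the sums below.

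Summing \eqref{eq:Lyap} with $l=8$ over $k\le n$, and letting $n\to\infty$, shows that
\[
\delta\,\E\int\sum_km^{(k)}(O^{(k)})^8\,1_{\sigma_k\le S}\,d^2x
\]
stays bounded as $\delta\to0$. By Cauchy--Schwarz and \eqref{eq:freeze}, we may therefore replace $\psi^{(k+j)}$ by $\psi^{(k)}$ in $\langle O^4\rangle$. Then \eqref{eq:Lyap} with $l=4$ gives $\langle O^4\rangle\le C\langle1\rangle$. We fix $M_0$ so large that $\langle1_{O>M_0}\rangle$ is less than half of the lower bound of Step 1.

\textit{Step 3:} Choice of a scale. Koebe's theorem gives $R_s(x)\ge cR_s(0)Y_s(x)^2$. So the condition $Y^{(k)}\le e^{-k/3}$ holds for all $x$ with $\sigma_k(x)\le S$, once $k$ exceeds a random threshold. It does not affect the limit, and
\begin{equation}\label{eq:tamemass}
\langle1_{\text{tame}}\rangle\ge c\|\psi\|.
\end{equation}
On a tame window, $m^{(k)}\le e^{-\delta k/3}e^{2k}(Y^{(k)})^2$. Since $\delta\sum_{k\ge0}e^{-\delta k/3}\to3$, we obtain \eqref{eq:tame}.

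\textit{Step 4:} Lower bound. Let $r=e^{-k}/32$. If the window survives, the ball crosses the annulus $B(x,r)\setminus B(x,r/2)$ between $\sigma_k$ and $\sigma_{k+5}$. During this period, $m_s\ge\eta_0^3m^{(k)}$. If the window is tame, then outside an event of conditional probability $\eta_0^2/2$, the distance across the annulus is at least $c\ell^{(k)}$ and $\ell_s\le C\ell^{(k)}$ throughout the period. So the period contributes at least $cm^{(k)}$ to the conditional expectation of $\int_0^S m\,dt/\ell$. Each time belongs to at most six such periods. We conclude by \eqref{eq:tamemass} and \eqref{eq:Nlimit}, applied to a deterministic $\psi$ close to $1_{[0,S]}$.
\end{proof}

\section{Renewal}

The next proposition says that each tame window contains a piece of growth on which the ratio of the two clocks is nearly a fixed constant.

\begin{Prop}\label{prop:renewal}
For small $\eps>0$, there are constants $\kappa\in[0,C]$, $c_\eps>0$ and $k_\eps$, independent of $S$, with the following property. Let $k\ge k_\eps$ and $z\in\D$. Write $\sigma=\sigma_k(z)$ and $r=e^{-k}/32$. There is a random continuous function $\Psi_z(s,x)\in[0,1]$, equal to zero unless the $k$-th window of $z$ is tame, such that:
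\begin{enumerate}
\item[(a)] $\Psi_z$ is supported in $\{\sigma\le s\le S+1,\ |x-z|\le r\}$. On its support, for $x\in\Omega_s$, the quantity $|s-\sigma|+|g_s(x)-g_\sigma(z)|$ is at most a random variable that does not depend on $z$ and tends to $0$ as $k\to\infty$.
\item[(b)] For every bounded $\F_\sigma$-measurable $V\ge0$ that vanishes on $\{\sigma<s_0\}$ for some $s_0>0$,
\begin{gather*}
\|V\Psi_z\|\ge c_\eps\,\E\big(VY_\sigma(z)^2;\ \text{tame}\big),\\
\Lim\E\big|\E\big(A_\delta(V\Psi_z)-\kappa N_\delta(V\Psi_z)\mid\F_\sigma\big)\big|\le C\eps\|V\Psi_z\|.
\end{gather*}
\end{enumerate}
\end{Prop}

In the rest of this section, we condition on $\F_\sigma$ and assume that the window is tame. We write $Y_\sigma$ for $Y_\sigma(z)$, and $y_s=-\log|g_s|$ for the Green function with pole at the target. By (M1), we may use coordinates in which $B(z,r)$ is the unit disk $B_1$. In these coordinates, $\Omega_\sigma\supset B_8$, and the oscillation of $u_\sigma$ on $B_4$ is at most $M_0$. The expressions $R^{-2}d^2x$ and $dt/\ell$ do not change.

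\subsection{Construction of the shortcut}

\paragraph{Parameters.} We choose, in this order, a width $a>0$ depending only on $\eta_0$, a radius $\rho>0$ depending on $\eps$, and $\varrho=\min(a,\rho)/1000$. A small gap $b>0$ and a large number $K>1/\varrho$ are chosen afterwards. Set
\[
I=[\tfrac1{20}+b,1+a]\times[-a,a],\qquad J=\overline B_{1/20},\qquad o=-\tfrac1{20},\qquad W=B(o,\tfrac1{100}).
\]
Let $I_K$ and $J_K$ be the closed $1/K$-neighborhoods of $I$ and $J$, which are disjoint for large $K$. Let $F\le0$ be a smooth function supported in $I_K\cup J_K$ and equal to $-K$ on $I\cup J$. We write $D^F=D_{h+F}$ and $d^F=D^F(v,\cdot)$. The ball for $D^F$ will enter $I$, cross the gap and fill $J$. We then observe it near $o$, on the far side of $J$.

\paragraph{The approach.} Let $T'$ and $T''$ be the minima of $d$ on $\overline B_1$ and on $\overline B_{1/2}$. Let $E$ be the event that:
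\begin{itemize}
\item at all radii in $[t(\sigma),T'')$, the capacity time is at most $S$, the point $z$ is in the unexplored domain, and $Y(z)\ge\eta_0Y_\sigma$;
\item some point $p\in\partial B_1$ with $d(p)=T'$ satisfies $|p-1|\le a$;
\item the harmonic extensions of $h$ from $\partial B_4$ and from $\partial B_{2/5}$ have oscillation at most $M_1$ on $B_{7/2}$ and on $B_{1/3}$, respectively.
\end{itemize}
Survival implies the first condition. The third has conditional probability at least $1-\eta_0^2/2$ for a large constant $M_1$. We rotate the coordinates by one of finitely many angles, chosen in an $\F_\sigma$-measurable way, so that
\[
\Pro(E\mid\F_\sigma)\ge p_0:=c\,a\,\eta_0^2.
\]
The event $E$ is determined by $\F_\sigma$ and by the field outside $B_{2/5}$.

\paragraph{The gap.} Let $\Delta=D(I,J)$. There is almost surely a unique geodesic $\Gamma$ from $I$ to $J$. To see this, let $f$ be smooth with compact support. The map $\lambda\mapsto D_{h+\lambda f}(I,J)$ is locally Lipschitz. By Fubini and Cameron--Martin, it is almost surely differentiable at $0$. Its derivative is then $\xi$ times the integral of $f$ against the length measure of any geodesic. Taking countably many $f$ shows that all geodesics have the same length measure.

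Let $Z$ be the midpoint of $\Gamma$. Let $e$ be the sum of the diameters of $I_K$ and $J_K$ for the internal metric of $D^F$ on $B_2$. We denote by $(\cdot,\cdot)_\nabla$ the Cameron--Martin inner product. Let $G$ be the event that:
\begin{enumerate}
\item[(G1)] every path starting in $\overline B_2$ with $D$-length at most $4\Delta$ has Euclidean diameter at most $\varrho$;
\item[(G2)] $e\le\Delta/2$ and $e<D(I_K,J_K)$;
\item[(G3)] every $D$-geodesic from a point of $I_K$ to a point of $J_K$, of length at most $\Delta+e$, contains $Z$;
\item[(G4)] $(h,F)_\nabla+\frac12(F,F)_\nabla\le K'$.
\end{enumerate}
The event $G$ depends only on $h|_{B_3}$ modulo constants. Its probability can be made as close to $1$ as we wish by choosing $b$, then $K$, then $K'$. For (G1), note that $\Delta\to0$ as $b\to0$. For (G2), note that $e\to0$ as $K\to\infty$, since every point of $I_K\cup J_K$ is $D$-close to a large compact subset of the interior of $I\cup J$. For (G3), any sequence of such geodesics converges to $\Gamma$ as $K\to\infty$. Applying (M3) to the first and last thirds shows that they eventually meet $\Gamma$ both before and after $Z$. By uniqueness of $\Gamma$, they contain $Z$.

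Let $\iota$ be the restriction of $h$ to $B_{1/4}$, modulo constants. Let $d_\iota$ be the distance from $Z$ for the internal metric of $D^F$ on $B_{1/4}$. On $G$, the point $Z$ and the function $d_\iota/\Delta$ are determined by $\iota$.

\begin{Lem}\label{lem:geometry}
On $E\cap G$, set $T=d^F(Z)$. For $t\in[\Delta,2\Delta]$, the ball $\mathcal B=\{d^F\le T+t\}$ has the following properties.
\begin{enumerate}
\item[(i)] $\mathcal B\cap W=\{d_\iota\le t\}\cap W$.
\item[(ii)] $\mathcal B$ contains $J_K$. Every point of $\mathcal B\cap W$ is joined to $J_K$ by a path in $\mathcal B$ of diameter at most $\varrho$.
\item[(iii)] The point $w_1=o-\rho/2$ lies in the unexplored domain of $\mathcal B$, and the Green function there is at least $c_\rho Y_\sigma$. The capacity time of $\mathcal B$ is at most $S+1$.
\end{enumerate}
\end{Lem}

\begin{proof}
\textit{Step 1:} Location of the ball. Let $T_0=D(v,I_K)$. Since $p\in I$, we have $T_0\le T'$. By (G1), $D(v,J_K)>T'+4\Delta$. Therefore
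\[
T_0\le d^F\le T_0+e\ \text{ on }I_K,\qquad T_0+e<d^F\le T_0+\Delta+e\ \text{ on }J_K,\qquad T\le T_0+\Delta.
\]
Consider a $D^F$-geodesic from $v$ to $x\in\mathcal B$. If it avoids $I_K\cup J_K$, then $d(x)\le T'+3\Delta$. If not, its portion after its last visit to $I_K\cup J_K$ has $D$-length at most $3\Delta$. Let $\mathcal K$ be the closed $2\varrho$-neighborhood of $I\cup J$. By (G1),
\begin{equation}\label{eq:contain}
\mathcal B\subset\{d\le T'+3\Delta\}\cup\mathcal K,\qquad\{d\le T'+3\Delta\}\cap B_{1-\varrho}=\emptyset.
\end{equation}

\textit{Step 2:} Forgetting the past. Let $x\in\mathcal B\cap W$. The geodesic to $x$ visits $I_K$ and then $J_K$. It cannot return to $I_K$, by the bounds above. Consider its portion between its last visit to $I_K$ and its first visit to $J_K$. Since $F$ vanishes on this portion and $F\le0$, it is also a $D$-geodesic. Its length is at most $\Delta+e$, so it contains $Z$ by (G3). After $Z$, the geodesic stays in $B_{1/4}$ by (G1). Hence $d^F(x)=T+d_\iota(x)$.

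Conversely, $d^F\le T+d_\iota$ by the triangle inequality. This proves (i). On $J_K$, we have $d^F\le T+\Delta/2+e\le T+\Delta$. Together with Step 1, this proves (ii).

\textit{Step 3:} Access to the target. Let $\Omega^\flat=O_{T'+3\Delta}$ be the domain for the original field, and let $y^\flat$ be its Green function. By (G1), $T'+3\Delta<T''$, so $y^\flat(z)\ge c\eta_0Y_\sigma$. By Harnack's inequality, $y^\flat\le y_\sigma\le C_0Y_\sigma$ on $B_3$. Follow the hyperbolic geodesic of $\Omega^\flat$ from $z$ towards the target, up to the point $x_*$ at which $y^\flat=2C_0Y_\sigma$. Its hyperbolic length is bounded in terms of $\eta_0$. By Koebe's theorem, it has bounded Euclidean length and stays at distance at least $c_0=c_0(\eta_0)\in(0,1)$ from $\partial\Omega^\flat$. We take $a=c_0/100$.

Let $y^*$ be the Green function of the component of $\Omega^\flat\setminus\mathcal K$ containing the target, extended by zero. By the maximum principle, $y^*\ge y^\flat-C_0Y_\sigma$ off $\mathcal K$. Hence $y^*(x_*)\ge C_0Y_\sigma$.

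Follow the hyperbolic geodesic backwards from $x_*$ until it first meets $\partial B_1$. Since $p\notin\Omega^\flat$, this arc stays at distance at least $c_0$ from $p$. It therefore stays at distance at least $c_0/3$ from the segment $[0,1]$. Continue radially to $\partial B_{1/4}$, then along this circle to $-1/4$ without crossing the positive axis, then along the real axis to $w_1$. The resulting path has bounded length, and its distance to $\mathcal K\cup\partial\Omega^\flat$ is bounded below in terms of $\rho$. For large $k$, it is far from the target, because $Y_\sigma\le e^{-k/3}$. Harnack's inequality gives $y^*(w_1)\ge c_\rho Y_\sigma$, and \eqref{eq:contain} gives the first part of (iii).

Finally, removing $\mathcal K$ from $\Omega^\flat$ increases the capacity time by at most $\sup_{\mathcal K}y^\flat$. This is less than $1$ for large $k$.
\end{proof}

\subsection{Selection of a common law}

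We now arrange that the inner field has a law that does not depend on the past. For the actual field $h$, let $\iota^F$ be the restriction of $h-F$ to $B_{1/4}$, modulo constants.

\begin{Lem}\label{lem:select}
One can choose $b$, $K$, $K'$ and a deterministic nonzero finite measure $\mu$ with the following property. For every tame window, there is a random variable $\mathbf s\in[0,1]$, which vanishes unless $h-F\in E\cap G$, such that
\[
\E\big(\mathbf s\,\Phi(\iota^F)\mid\F_\sigma\big)=\mu(\Phi)\qquad\text{for all measurable }\Phi\ge0.
\]
\end{Lem}

\begin{proof}
\textit{Step 1:} Uniform densities. Take a zero-boundary GFF $h^\circ$ on a disk, and two smaller concentric disks. Let $f$ range over the harmonic functions that vanish at the center and are bounded by $M_1$ on the middle disk. Let $\chi$ be a cutoff supported in the middle disk and equal to $1$ on the smallest one. The functions $\chi f$ form a bounded subset of $C_c^\infty$. So
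\[
X=\sup_f\big(|(h^\circ,\chi f)_\nabla|+\tfrac12(\chi f,\chi f)_\nabla\big)
\]
has Gaussian tails. On the smallest disk, the law of $h^\circ+f$ is therefore bounded below and above by the laws of $h^\circ$ weighted by $e^{-X}$ and by $e^X$.

\textit{Step 2:} Minorization. Let $\Pro_0$ be the law of a zero-boundary GFF on $B_4$, and let $\mathbf m$ be the law of $\iota$ under $\Pro_0$. First condition on the field outside $B_{2/5}$, and apply Step 1 with the radii $2/5$, $1/3$ and $1/4$. The law of $\iota$ for a zero-boundary GFF on $B_{2/5}$ is equivalent to $\mathbf m$. We obtain
\[
\Pro(E,\ \iota\in\cdot\mid\F_\sigma)\ge p_0\Lambda_-\,\mathbf m,
\]
where $\Lambda_->0$ is a fixed function of $\iota$. Next condition on the field outside $B_4$, and use the radii $4$, $7/2$ and $3$. This gives
\[
\Pro(E\setminus G,\ \iota\in\cdot\mid\F_\sigma)\le\Lambda_+\,\mathbf m,\qquad\Lambda_+=\E_0(e^X1_{G^c}\mid\iota).
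\]
The function $\Lambda_-$ does not depend on $b$, $K$ or $K'$, whereas $\Lambda_+\to0$ in $L^1(\mathbf m)$ as $\Pro_0(G^c)\to0$. We choose the parameters so that
\[
\mu_0=\tfrac12p_0\Lambda_-1_{\{\Lambda_+\le p_0\Lambda_-/2\}}\,\mathbf m
\]
is nonzero. The law of $\iota$ on $E\cap G$ then dominates $\mu_0$. So there is a weight $\mathbf s_0(h)\in[0,1]$, supported on $E\cap G$, under which $\iota$ has conditional law $\mu_0$.

\textit{Step 3:} Shift. Set $\mu=e^{-K'}\mu_0$ and
\[
\mathbf s(h)=e^{-K'}\,\mathbf s_0(h-F)\exp\big((h,F)_\nabla-\tfrac12(F,F)_\nabla\big).
\]
This is at most $1$ by (G4). Since $F$ is supported in $\Omega_\sigma$ and $(u_\sigma,F)_\nabla=0$, the conclusion is the Cameron--Martin formula, applied conditionally on $\F_\sigma$.
\end{proof}

\subsection{Comparison with the local growth}

On $\{\mathbf s>0\}$, Lemma \ref{lem:geometry} applied to $h-F$ describes the actual growth. From now on, $T$ and $\Delta$ are those of $h-F$. We call a time $s$ \emph{special} if $t(s)-T\in[\Delta,2\Delta]$.

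\begin{proof}[Proof of Proposition \ref{prop:renewal}]
\textit{Step 1:} Local observables. Let $w_0=o-1/150$, and let $P_s$ be the component of $\Omega_s\cap W$ containing $w_0$. It is $\F_s$-measurable and simply connected. Denote by $\tilde y_s$ its Green function with pole $w_0$, by $\tilde R_s=e^{-\tilde\tau_s}$ its conformal radius, and by $\tilde u_s$ the harmonic extension of $h$ to $P_s$. Set $\tilde\ell_s=\tilde R_s^{\xi Q}e^{\xi\tilde u_s}$.

The value $\tilde u_s(x)$ is a function of $P_s$ and $h|_{P_s}$. Indeed, it is the almost sure limit of the averages of $h$ along the level curves of the Green function of $P_s$ with pole $x$, as they approach the boundary along a geometric sequence. At special times, $\tilde y_s$ and $\tilde R_s$ are continuous and nonincreasing, by the same argument as for $\Omega_s$.

Fix a continuous cutoff $\chi$ supported in $B(o,\rho)$ and equal to $1$ on $B(o,\rho/2)$. Fix a smooth cutoff $\theta$ supported in $[1,2]$ and equal to $1$ on $[5/4,7/4]$. Both take values in $[0,1]$. Write $\theta_s=\theta((t(s)-T)/\Delta)$, and set
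\[
a_\delta=\delta\int\chi\,d^2x\int\theta_s\,\tilde y_s^{2+\delta}\tilde R_s^{-2}\,\frac{dt(s)}{\tilde\ell_s},\qquad
n_\delta=\delta\int\chi\,d^2x\int\theta_s\,\tilde y_s^{2+\delta}\tilde R_s^{-2}\,d\tilde\tau_s .
\]
By Lemma \ref{lem:geometry}(i), on $\{\mathbf s>0\}$, these are fixed functions of $\iota^F$. They do not depend on the additive constant in the field.

\textit{Step 2:} Boundary Harnack estimate. Let $s$ be special, and let $r'\in[\rho/32,1/400]$. Let $\mathcal C(r')$ be the component of $\partial B(o,r')\cap\Omega_s$ containing $o-r'$. By Lemma \ref{lem:geometry}(ii), its endpoints are joined to $J_K$ within the ball, by paths of diameter at most $\varrho$. So it is a crosscut of $\Omega_s$ that separates $\Omega_s\cap B(o,r'/2)$ from $\Omega_s\setminus B(o,2r')$.

Behind $\mathcal C(1/400)$, both $y_s$ and $\tilde y_s$ are positive and harmonic, and both vanish on $\partial\Omega_s$. The extremal distance between $\mathcal C(1/400)$ and $\mathcal C(2\rho)$ tends to infinity as $\rho\to0$. Map this region to a half-plane and use Schwarz reflection. For small enough $\rho$, the ratio $y_s/\tilde y_s$ then varies by a factor of at most $1+\eps$ behind $\mathcal C(2\rho)$. This fixes $\rho$.

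Set $\lambda_s=Y_s(w_1)/\tilde y_s(w_1)$. Since $Y_s=2y_s(1+O(y_s))$, we have for large $k$
\begin{equation}\label{eq:BHP}
Y_s(x)=(1+O(\eps))\,\lambda_s\,\tilde y_s(x),\qquad x\in\Omega_s\cap B(o,\rho).
\end{equation}
By Lemma \ref{lem:geometry} and Harnack's inequality, $c_1Y_\sigma\le\lambda_s\le C_1Y_\sigma$, with constants that depend on $\rho$. We define
\[
\Psi_z(s,x)=\mathbf s\,\chi(x)\,\theta_s\,(c_1Y_\sigma/\lambda_s)^2 .
\]

\textit{Step 3:} Proof of (a). The support property follows from Lemma \ref{lem:geometry}(iii). At special times, $t(s)-t(\sigma)\le D(w_1,\partial\Omega_\sigma)$. So $s-\sigma\to0$ uniformly in $z$ as $k\to\infty$. Since $Y_s(w_1)\ge c_\rho Y_\sigma$, the bound \eqref{eq:move} shows that $g_s(w_1)-g_\sigma(w_1)\to0$. Koebe's theorem gives $|g_\sigma(w_1)-g_\sigma(z)|\le CY_\sigma$. Finally, $x$ and $w_1$ lie in the connected set $P_s$, whose diameter in the original coordinates is at most $r$. By Beurling's estimate, the diameter of $g_s(P_s)$ tends to $0$ uniformly.

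\textit{Step 4:} Replacing the observables. We claim that, with errors $o(1)$ in $L^1$ as $\delta\to0$,
\begin{equation}\label{eq:replace}
\begin{aligned}
A_\delta(\Psi_z)&=(1+O(\eps))\,c_1^2Y_\sigma^{2+\delta}\,\mathbf s\,a_\delta+o(1),\\
N_\delta(\Psi_z)&=(1+O(\eps))\,c_1^2Y_\sigma^{2+\delta}\,\mathbf s\,n_\delta+o(1).
\end{aligned}
\end{equation}
By \eqref{eq:BHP}, we can replace $Y_s$ by $\lambda_s\tilde y_s$. Also, $\lambda_s^\delta=(1+O(\delta))Y_\sigma^\delta$. It remains to replace $R_s$ and $u_s$.

Let $x\in P_s\cap B(o,\rho)$ and $s\ge\sigma$. By Beurling's estimate,
\[
0\le\log(R_s/\tilde R_s)\le C\sqrt{R_s}\qquad\text{at }x.
\]
Conditionally on $\F_s$, the difference $\tilde u_s(x)-u_s(x)$ is a centered Gaussian variable with variance $\log(R_s/\tilde R_s)$. Hence
\[
\E\Big(\Big|\frac{R_s^2\ell_s}{\tilde R_s^2\tilde\ell_s}-1\Big|\ \Big|\ \F_s\Big)\le CR_s^{1/4}.
\]
To bound the error in the first line of \eqref{eq:replace}, we use $\Psi_z\le1$ and apply this estimate at each deterministic value of the radius $t$. The expected error is at most a constant times the expected integral of $R_s^{1/4}$ against $A_\delta$, over $\sigma\le s\le S+1$ and $x\in B(o,\rho)$. This tends to $0$ by Proposition \ref{prop:upper}.

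For the second line, note that $R^{-2}d\tau=\frac12d(R^{-2})$ and that $|\tilde R^{-2}-R^{-2}|\le CR^{-3/2}$. The function $\theta_s$ has bounded variation, and $\tilde y_s$ is nonincreasing. Let $s_*$ be the first special time. Integrating by parts twice, for fixed $x$, gives
\[
\Big|\int\theta_s\tilde y_s^{2+\delta}\,d(\tilde R_s^{-2}-R_s^{-2})\Big|
\le C\tilde y_{s_*}^{2+\delta}R_{s_*}^{-3/2}+C\int\tilde y_s^{2+\delta}R_s^{-3/2}\,d\tau_s ,
\]
where the integrals are over special times. Multiply by $\delta Y_\sigma^{2+\delta}\chi$, integrate over $x$, and use \eqref{eq:BHP}. The first term contributes $O(\delta)$. The second is bounded by a constant times the integral of $R_s^{1/2}$ against $N_\delta$, which tends to $0$ in $L^1$. This proves \eqref{eq:replace}.

\textit{Step 5:} The local growth has positive capacity. We show that $\liminf_{\delta\to0}N_\delta(\Psi_z)>0$ on $\{\mathbf s>0\}$. Let $s_1<s_2$ be the times at which $t(s)-T$ equals $5\Delta/4$ and $7\Delta/4$. Choose $x\in\Omega_{s_1}\cap B(o,\rho/32)$ so close to the ball that it leaves the domain at some time $s_3<s_2$. Then $Y_s(x)\to0$ as $s\uparrow s_3$. By \eqref{eq:Hadamard},
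\begin{equation}\label{eq:diverge}
\int_{s_1}^{s_3}\!\int|\zeta-g_s(x)|^{-2}\,\nu_s(d\zeta)\,ds=\infty.
\end{equation}

Consider the images under $g_s$ of $\mathcal C(\rho/4)$ and of the region behind $\mathcal C(\rho/16)$. They are connected. By Lemma \ref{lem:geometry}(iii), Harnack's inequality and Koebe's theorem, each has diameter at least $c_\rho Y_\sigma$. The extremal distance between them is bounded below. So their Euclidean distance is at least some $2r_1>0$, uniformly in $s\in[s_1,s_3)$. It follows that $\chi\circ f_s=1$ on $\D\cap B(g_s(x),2r_1)$.

By \eqref{eq:diverge}, the measure $\nu_s(d\zeta)\,ds$ charges $\{|\zeta-g_s(x)|\le r_1\}$. The computation leading to \eqref{eq:Nlimit}, together with Fatou's lemma, now gives the claim.

\textit{Step 6:} Conclusion. Take conditional expectations in \eqref{eq:replace} and use Lemma \ref{lem:select}. On tame windows,
\begin{align*}
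\E(A_\delta(\Psi_z)\mid\F_\sigma)&=(1+O(\eps))\,c_1^2Y_\sigma^{2+\delta}\mu(a_\delta)+o(1),\\
\E(N_\delta(\Psi_z)\mid\F_\sigma)&=(1+O(\eps))\,c_1^2Y_\sigma^{2+\delta}\mu(n_\delta)+o(1).
\end{align*}
The numbers $\alpha=\Lim\mu(a_\delta)$ and $\beta=\Lim\mu(n_\delta)$ do not depend on the window. By Proposition \ref{prop:tame}, there are $z$, $k\ge k_\eps$ and $s_0>0$ for which the window is tame and $\sigma\ge s_0$ with positive probability. For this window, Step 5 and Fatou's lemma give $\beta>0$. Proposition \ref{prop:upper}, applied to $1_{\sigma\ge s_0}\Psi_z$, gives $\beta<\infty$ and $\alpha\le C\beta$. Here $C$ does not depend on $\eps$. We obtain (b) with $\kappa=\alpha/\beta$ and $c_\eps=c_1^2\beta/2$.
\end{proof}

\section{Convergence of the driving measure}\label{sec:conv}

\subsection{Contraction}

Fix $\eps$, let $\kappa$ be given by Proposition \ref{prop:renewal}, and set $X_\delta=A_\delta-\kappa N_\delta$.

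\begin{Prop}\label{prop:contraction}
For every $s_0>0$ and every test function $\psi$ that vanishes for $s\le s_0$,
\[
\mathbf p(\psi):=\Lim\E\big|\E(X_\delta(\psi)\mid\F_{s_0})\big|\le C\eps\|\psi\|.
\]
\end{Prop}

\begin{proof}
\textit{Step 1:} The best constant. Let $C_*$ be the smallest constant such that $\mathbf p(\psi)\le C_*\|\psi\|$ for all $s_0$ and all such $\psi$. It is finite by Proposition \ref{prop:upper}. By \eqref{eq:adapt}, it is also the best constant over adapted test functions. Let $C_2$ be the constant in the second inequality of Proposition \ref{prop:renewal}(b). Suppose that $C_*>C_2\eps$.

\textit{Step 2:} Removing the renewed part. Let $\psi$ be adapted, with $\|\psi\|>0$, and let $S$ be a horizon beyond which it vanishes. For large $k$, take a square lattice $\mathcal L$ of mesh $e^{-k}/8$, and set
\[
\Psi=\sum_{z\in\mathcal L\cap\D}\psi^{(k)}(z)\,\Psi_z .
\]
The terms have disjoint supports. The coefficient $\psi^{(k)}(z)$ is $\F_{\sigma_k(z)}$-measurable, and it vanishes if $\sigma_k(z)\le s_0$. So Proposition \ref{prop:renewal}(b) gives
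\[
\mathbf p(\Psi)\le C_2\eps\|\Psi\|.
\]
Now average over the translates of $\mathcal L$, and use the first inequality in (b) together with \eqref{eq:tame}. There are arbitrarily large $k$, and a deterministic translate for each of them, such that
\[
\|\Psi\|\ge c_\eps'\|\psi\|,
\]
where $c_\eps'>0$ does not depend on $\psi$. By (a) and the continuity of $\psi$, the function $(\Psi-\psi)_+$ tends to $0$ as $k\to\infty$, uniformly over the points $(s,x,g_s(x))$. Therefore $\|(\Psi-\psi)_+\|\to0$.

\textit{Step 3:} Conclusion. Write $\psi=\Psi+(\psi-\Psi)_+-(\Psi-\psi)_+$, and apply the definition of $C_*$ to the last two terms. Since $\|\cdot\|$ is additive,
\[
\mathbf p(\psi)\le C_*\|\psi\|-(C_*-C_2\eps)\|\Psi\|+2C_*\|(\Psi-\psi)_+\|.
\]
Letting $k\to\infty$, we find that
\[
\mathbf p(\psi)\le\big(C_*-c_\eps'(C_*-C_2\eps)\big)\|\psi\|.
\]
If $\|\psi\|=0$, then $\mathbf p(\psi)=0$ and the same bound holds. This contradicts the minimality of $C_*$.
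\end{proof}

\subsection{Proof of the main statement}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\textit{Step 1:} From conditional expectations to convergence. Let $\psi(s,w)$ be a deterministic test function. Take a piecewise linear partition of unity $(\theta_i)$ in time, of small mesh $1/n$, with $\theta_i$ supported on $[s_{i-1},s_{i+1}]$. Set
\[
X^i=X_\delta(\theta_i\psi),\qquad\bar X^i=\E(X^i\mid\F_{s_{i-1}}).
\]
By Proposition \ref{prop:contraction},
\[
\Lim\sum_i\E|\bar X^i|\le C\eps\|\psi\|.
\]
The variable $X^i$ is $\F_{s_{i+1}}$-measurable. So the variables $X^i-\bar X^i$ are orthogonal as soon as their indices differ by at least $2$. By \eqref{eq:L2},
\[
\Lim\E\Big(\sum_i(X^i-\bar X^i)\Big)^2\le C_\psi/n.
\]
Letting $n\to\infty$ and using \eqref{eq:Nlimit}, we obtain
\begin{equation}\label{eq:final}
\Lim\E\Big|A_\delta(\psi)-2\pi\kappa\int\!\!\int\psi\,d\nu_s\,ds\Big|\le C\eps\|\psi\|.
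\end{equation}

\textit{Step 2:} The normalizing constants. Fix a deterministic test function $\psi_0(s)$ with $\int\psi_0\,ds=1$, and set $c_\delta=\E A_\delta(\psi_0)$. This definition involves neither $\eps$ nor the ultrafilter. Applying \eqref{eq:final} to $\psi_0$ gives $|\Lim c_\delta-2\pi\kappa|\le C\eps$. We may therefore replace $2\pi\kappa$ by $c_\delta$ in \eqref{eq:final}, and then let $\eps\to0$. This shows that
\[
\Lim\E\Big|A_\delta(\psi)-c_\delta\int\!\!\int\psi\,d\nu_s\,ds\Big|=0.
\]
By linearity and \eqref{eq:L2}, the same holds for every continuous $\psi$ with compact support in $[0,\infty)\times\overline\D$. It also holds for $\psi=1_{[0,1]}(s)$. Propositions \ref{prop:upper} and \ref{prop:tame} then give $c\le\Lim c_\delta\le C$. Since the sequence and the ultrafilter were arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Watabiki}]
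The integral is nondecreasing in $a$. For $a=\xi Q-\delta$, it equals $\delta^{-1}A_\delta[0,S]$, which is finite by \eqref{eq:L2}. For $a=\xi Q$, it is at least $\delta^{-1}A_\delta[0,S]$ for every $\delta$. By Theorem \ref{thm:main}, this lower bound tends to infinity in probability.
\end{proof}

\end{document}
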